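\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\mZ}{\mathbb Z}
\newcommand{\mR}{\mathbb R}
\newcommand{\mH}{\mathbb H}
\newcommand{\mF}{\mathbb F}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cone}{Cone}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{lemma}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[Thm]{Definition}

\begin{document}

\title[CAT(-1)-manifolds with no Riemannian smoothings]
{Locally CAT(-1)-manifolds with no Riemannian smoothings in every dimension $\geq 4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each $n\geq 4$ we construct a closed smooth $n$-manifold $M$ with a locally CAT(-1)-metric, such that $\tilde M$ is diffeomorphic to $\mR^n$, the boundary $\partial^\infty\tilde M$ is homeomorphic to $S^{n-1}$, and no finite index subgroup of $\pi_1(M)$ embeds in the fundamental group of a complete Riemannian manifold of nonpositive sectional curvature. This answers a question of Davis, Januszkiewicz and Lafont, in every dimension where such a manifold can exist. In dimension four, a different obstruction gives cubical locally CAT(-1)-manifolds with virtually special fundamental group and no Riemannian smoothing.
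\end{abstract}

\maketitle

\section{Introduction}

A closed manifold can be nonpositively curved in two senses: it can carry a Riemannian metric of nonpositive sectional curvature, or merely a locally CAT(0)-metric. A {\it Riemannian smoothing} of a manifold of the second kind is a homeomorphism to a manifold of the first kind. Up to dimension three, Riemannian smoothings always exist. Davis and Januszkiewicz \cite{DJ} showed that they can fail to exist in dimensions $\geq 5$.

Dimension four was settled by Davis, Januszkiewicz and Lafont \cite{DJL}. They found a smooth locally CAT(0) $4$-manifold, covered by the standard $\mR^4$, whose fundamental group is not that of a closed Riemannian manifold of nonpositive curvature. Their obstruction is a flat which is knotted at infinity, so it needs zero curvature. They ended by asking whether there is a smooth, locally CAT(-1)-manifold $M^n$, with $\partial^\infty\tilde M$ homeomorphic to $S^{n-1}$, which carries no Riemannian metric of nonpositive curvature. We show that there is one for every $n\geq 4$. Recall that a {\it Hadamard manifold} is a complete, simply connected Riemannian manifold of nonpositive sectional curvature.

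\vskip 10pt

\noindent{\bf Main Theorem:} For every $n\geq 4$, there is a closed connected $n$-manifold $M$ such that:
\begin{enumerate}
\item $M$ is a PL-manifold with a piecewise hyperbolic, locally CAT(-1)-metric.
\item $M$ is smoothable, $\tilde M$ is diffeomorphic to $\mR^n$, and $\partial^\infty\tilde M$ is homeomorphic to $S^{n-1}$.
\item $\pi_1(M)$ retracts onto an infinite subgroup $G$, and every isometric action of a finite index subgroup of $G$ on a Hadamard manifold has a fixed point. In particular, {\bf no} finite index subgroup of $\pi_1(M)$ embeds in the fundamental group of a complete Riemannian manifold of nonpositive sectional curvature, of any dimension.
\item If $M'$ is a finite cover of $M$ and $W$ is any connected manifold, then $M'\times W$ is not homotopy equivalent to a complete Riemannian manifold of nonpositive sectional curvature.
\end{enumerate}

\vskip 10pt

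The manifolds of \cite{DJL} are cubical and have linear fundamental groups. Our group $G$ has Kazhdan's property (T), so $M$ has no locally CAT(0) cubulation. The second result shows that strictly negatively curved examples exist among cubical manifolds too. A {\it square} in a simplicial complex is a $4$-cycle with no diagonal.

\vskip 10pt

\noindent{\bf Cubical Theorem:} For every $d\geq 4$, there is a closed connected $4$-manifold $Z$ such that:
\begin{enumerate}
\item $Z$ has a cubulation whose vertex links are flag triangulations of $S^3$ with no squares, and so $Z$ has a locally CAT(-1)-metric.
\item $Z$ is smoothable, $\tilde Z$ is diffeomorphic to $\mR^4$, and $\partial^\infty\tilde Z$ is homeomorphic to $S^3$.
\item $\pi_1(Z)$ is virtually special, but has no free isometric action on a Hadamard manifold of dimension $\leq d$. In particular, $Z$ has no Riemannian smoothing.
\end{enumerate}

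\vskip 10pt

Here some bound on the dimension is unavoidable. A torsion free, finitely generated, virtually special group embeds in some $GL_N(\mZ)$ \cite{HW}, and hence acts freely on a symmetric space of nonpositive curvature.

The plan of the proof is as follows. In Section 3 we produce negatively curved $2$-complexes $K$ whose fundamental groups act badly on Hadamard manifolds. For the Main Theorem, $K$ is made of triangles and we apply a known spectral criterion. For the Cubical Theorem, $K$ is made of squares and we give a direct argument with angles. In Section 4 we show that a triangle complex of this sort is, up to homotopy, a retract of a closed smooth locally CAT(-1)-manifold of any dimension $\geq 4$. We first thicken $K$ to an open $4$-manifold whose cells are products of a cell of $K$ with an orthant. We then replace each of these cells by a compact hyperbolic manifold with corners, cut from an arithmetic manifold in such a way that the triangles of $K$ survive. In Section 5 we close up the thickening of the square complex by reflections instead.

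\section{Earlier obstructions.}

We review the known ways of ruling out a Riemannian smoothing, and the work on which our construction draws.

\subsection{Example: exotic topology.} The manifolds in \cite{DJ} have no PL structure, or a universal cover other than $\mR^n$, or a boundary at infinity other than $S^{n-1}$. The strict hyperbolization of Charney and Davis \cite{CD} gives locally CAT(-1) examples of this sort; see \cite[Section 2]{DJL}. The question above is phrased so as to exclude them. In dimension four, Lytchak, Nagano and Stadler \cite{LNS} have since proved that every CAT(0)-manifold is homeomorphic to $\mR^4$. In the other direction, Ontaneda \cite{On} showed that strict hyperbolizations of smooth manifolds do have Riemannian smoothings when the hyperbolizing piece is large.

\subsection{Example: configurations of flats.} Sathaye \cite{Sa} extended the method of \cite{DJL} from knots to links at infinity. Stadler \cite{Sta} obtained $4$-dimensional examples from patterns of incompressible tori. These arguments need subgroups isomorphic to $\mZ^2$, which a hyperbolic group does not have.

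\subsection{Example: fixed points.} For groups, as opposed to manifolds, there is an obstruction from harmonic maps. It goes back to Wang \cite{Wa}; see also Gromov \cite{Gr2}. We use the following case of a theorem of Izeki and Nayatani \cite[Theorem 2]{IN}.

\begin{Thm}\label{t:IN}
Let $K$ be a finite connected $2$-dimensional simplicial complex. Suppose that each vertex link is a connected graph whose normalized Laplacian has first nonzero eigenvalue $>1/2$. Then every isometric action of $\pi_1(K)$ on a Hadamard manifold, or on a Hilbert space, has a fixed point.
\end{Thm}

The difficulty is to place such a $K$ inside a suitable manifold. Hu's relative hyperbolization \cite{Hu} makes a finite nonpositively curved polyhedron a retract of a closed locally CAT(0) PL-manifold. It is built from metric products, and does not give negative curvature. Relative strict hyperbolization \cite{Be, LR} gives aspherical manifolds with relatively hyperbolic fundamental group, but the induced metric need not be nonpositively curved. Closest to our construction is work of Manning and Ruffoni \cite{MR}, who embed triangle complexes with property (T) in negatively curved $3$-dimensional {\it pseudomanifolds}, whose boundary at infinity is a Pontryagin sphere. Theorem \ref{t:embed} below is a strictly negatively curved version of Hu's theorem for a class of $2$-complexes, valid in all dimensions $\geq 4$.

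\section{Special $2$-complexes.}

\begin{definition}
A {\em colored complex} is a finite connected $2$-dimensional simplicial complex whose vertices are colored $1,2,3$, with adjacent vertices colored differently. For integers $m_i\geq 2$, it has {\em type} $(m_1,m_2,m_3)$ if the link of each vertex of color $i$ has girth $\geq 2m_i$. The type is {\em hyperbolic} if $\sum 1/m_i<1$.
\end{definition}

A complex of hyperbolic type is locally CAT(-1) when its triangles are made hyperbolic with angles $\pi/m_i$. So it is aspherical, and its fundamental group is torsion free. Complexes of hyperbolic type to which Theorem \ref{t:IN} applies are known; see \cite{LMW}. For completeness we give an explicit one, whose links are the graphs of Wenger \cite{We}.

\begin{Prop}\label{p:tri}
There is a colored complex $K$ of type $(4,4,4)$ such that $\pi_1(K)$ is infinite, and every isometric action of a finite index subgroup of $\pi_1(K)$ on a Hadamard manifold or a Hilbert space has a fixed point.
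\end{Prop}

\begin{proof}
Let $\mF$ be the field with $11$ elements. Take as vertices the symbols $(i;a,\xi,\eta)$, where $i\in\mZ/3$ is the color, $a\in\mF$ and $\xi,\eta\in\mF^2$. Join $(i;a,\xi,\eta)$ to $(i+1;b,\xi',\eta')$ when
$$\xi'=\eta+b\,(a,a^2).$$
Fill in all triangles, and let $K$ be a connected component.

Fix a vertex of color $i-1$. Its neighbors of color $i$ are parametrized by $(a,\eta)$, and those of color $i+1$ by $(b,\xi')$. Two of them are adjacent exactly when the point $(b,\xi')\in\mF^3$ lies on the line through $(0,\eta)$ with direction $\nu_a=(1,a,a^2)$. So every link is the incidence graph of the points of $\mF^3$ and the lines with these $11$ directions. This graph is $11$-regular. It has no $4$-cycle, since two lines meet at most once. A $6$-cycle would give three distinct coplanar directions $\nu_a$, which the Vandermonde determinant forbids. Hence the girth is $\geq 8$.

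The square of the adjacency operator acts on functions on $\mF^3$ by $\phi\mapsto\sum_{a,t\in\mF}\phi(\,\cdot+t\nu_a)$. On the character with frequency $w\in\mF^3$, its eigenvalue is $11\cdot\#\{a: w\cdot\nu_a=0\}$. For $w\neq 0$ this is at most $22$. So the link is connected, and its normalized Laplacian has first nonzero eigenvalue at least $1-\sqrt{22}/11>1/2$. Theorem \ref{t:IN} now applies to all finite covers of $K$.

If $K$ has $T$ triangles, then it has $3T/11$ edges, so $\chi(K)>1$. As $K$ is aspherical, $\pi_1(K)$ is nontrivial, and hence infinite.
\end{proof}

An infinite cubulated group does not have property (T), so for square complexes we need an obstruction which depends on the dimension. Munro \cite{Mu} proves results in this spirit for actions on cube complexes.

\begin{Thm}\label{t:sq}
For every $d\geq 1$ there is a finite connected square complex $K$, whose vertex links have girth $\geq 5$, such that $\pi_1(K)$ has no free isometric action on a Hadamard manifold of dimension $\leq d$.
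\end{Thm}

Set $\epsilon=1/(50d)$. Partition $S^{d-1}$ into finitely many sets of angular diameter $\leq\epsilon$, say $r$ of them, and set $\delta=\epsilon/r^2$. The proof takes three steps.

\vskip 10pt
\noindent{\bf Step 1: Choosing the squares.}
\vskip 5pt

The complex has two vertices $x,y$, and $N\geq 1/\epsilon$ edges from $x$ to $y$, numbered $1,\dots,N$. A quadruple $(s_1,s_2,s_3,s_4)$ of edges determines a square attached along $s_1\bar s_2s_3\bar s_4$. This square adds the edges $s_4s_1$, $s_2s_3$ to the link of $x$, and the edges $s_1s_2$, $s_3s_4$ to the link of $y$. We claim that for large $N$ the squares can be chosen so that both links have girth $\geq 5$, and:
\begin{itemize}
\item[$(*)$] for any sets $A,A'$ of at least $\delta N$ edges each, some square has $s_1,s_3\in A$ and $s_2,s_4\in A'$.
\end{itemize}

We use Erd\H{o}s' deletion method. Fix an integer $R\geq 16/\delta^4$, and pick $RN$ quadruples independently and uniformly. For given $A,A'$, the number lying in $A\times A'\times A\times A'$ is binomial with mean $\geq 16N$. By Chernoff's bound, it is less than $8N$ with probability at most $e^{-2N}$. There are at most $4^N$ pairs $(A,A')$. So with probability tending to one, every pair has at least $8N$ quadruples.

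Each link has $N$ vertices and $2RN$ edges, and the endpoints of these edges are independent and uniform. The expected number of $k$-cycles in it, counting loops for $k=1$ and double edges for $k=2$, is at most $N^k(2RN)^k(2/N^2)^k=(4R)^k$. So with probability tending to one, the two links together have fewer than $N$ cycles of length $\leq 4$. Discarding one quadruple from each of these cycles proves the claim. Let $K$ be the resulting complex.

\vskip 10pt
\noindent{\bf Step 2: Finding a balanced position.}
\vskip 5pt

Suppose that $\pi_1(K)$ acts freely by isometries on a Hadamard manifold $X$ of dimension $\leq d$. After adding a Euclidean factor, we may assume that $\dim X=d$. Fix lifts $\tilde x,\tilde y\in\tilde K$, and let $g_s\tilde y$ be the endpoint of the lift of the edge $s$ starting at $\tilde x$. Since $\tilde K$ is a CAT(0) square complex, the elements $g_s\in\pi_1(K)$ are distinct. Each square gives a relation $g_{s_1}g_{s_2}^{-1}g_{s_3}g_{s_4}^{-1}=1$.

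Fix $o\in X\times X$, and let $(p,q)$ be a minimum of the proper function
$$(p,q)\longmapsto \frac1N\sum_s\dist(p,g_sq)+\epsilon\,\dist\big((p,q),o\big).$$
As the action is free, at most one index $s$ has $p=g_sq$. For every other index, let $u_s\in T_pX$ be the unit vector pointing to $g_sq$, and let $w_s\in T_qX$ be the unit vector pointing to $g_s^{-1}p$. Identify both tangent spaces isometrically with $\mR^d$, and put $z_s=(u_s,w_s)/\sqrt2\in S^{2d-1}$. For the exceptional index, if there is one, let $z_s$ be any unit vector.

The function $\dist(p,g_sq)$ is $\sqrt2$-Lipschitz, and has gradient $-\sqrt2z_s$ unless $s$ is exceptional. Minimality therefore gives
\begin{equation}\label{e:bal}
\Big|\frac1N\sum_s z_s\Big|\leq\epsilon+\frac2N\leq 3\epsilon.
\end{equation}

\vskip 5pt
\noindent{\bf Step 3: Comparing angles.}
\vskip 5pt

Each square of $K$ gives a geodesic quadrilateral in $X$, with vertices $p$, $g_{s_1}q$, $g_{s_1}g_{s_2}^{-1}p$, $g_{s_4}q$. If no $s_i$ is exceptional, its sides have positive length. Its angles then add up to at most $2\pi$, because $X$ is CAT(0). Translating each corner back to $p$ or $q$, we get
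\begin{equation}\label{e:ang}
\angle(u_{s_4},u_{s_1})+\angle(w_{s_1},w_{s_2})+\angle(u_{s_2},u_{s_3})+\angle(w_{s_3},w_{s_4})\leq2\pi.
\end{equation}

Sort the non-exceptional indices into $r^2$ classes, according to which parts of $S^{d-1}$ contain $u_s$ and $w_s$. Call an index {\it good} if it lies in a class with at least $\delta N$ members. At most $r^2\delta N+1\leq2\epsilon N$ indices are not good.

Given good indices $s,t$, apply $(*)$ to their classes. Then (\ref{e:ang}) yields
$$2\angle(u_s,u_t)+2\angle(w_s,w_t)\leq2\pi+8\epsilon.$$
So the cosines of these two angles add up to at least $-4\epsilon$. Writing $h_{st}=\langle z_s,z_t\rangle$, we obtain $h_{st}\geq-2\epsilon$, and therefore $h_{st}\geq h_{st}^2-4\epsilon$. There are at most $4\epsilon N^2$ remaining pairs, and they satisfy $h_{st}\geq h_{st}^2-2$. Hence
$$\Big|\frac1N\sum_sz_s\Big|^2=\frac1{N^2}\sum_{s,t}h_{st}\geq\frac1{N^2}\sum_{s,t}h_{st}^2-12\epsilon.$$
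The last average is the trace of the square of $\frac1N\sum z_sz_s^T$. This is a symmetric $2d\times2d$ matrix of trace one, so the average is at least $1/(2d)=25\epsilon$. With (\ref{e:bal}) we get $9\epsilon^2\geq13\epsilon$, which is false. This proves Theorem \ref{t:sq}.

\section{Constructing the manifolds.}

The Main Theorem is a consequence of the following result.

\begin{Thm}\label{t:embed}
Let $K$ be a colored complex of hyperbolic type, and let $n\geq4$. Then there are a closed connected $n$-manifold $M$, with properties (1) and (2) of the Main Theorem, and maps $K\to M\to K$ whose composite is homotopic to the identity.
\end{Thm}

Indeed, take $K$ from Proposition \ref{p:tri}. Then $G=\pi_1(K)$ is a retract of $\pi_1(M)$ with the required fixed point property. A finite index subgroup of $\pi_1(M)$ contains a finite index subgroup of the infinite group $G$, so it cannot act freely on a Hadamard manifold. This gives property (3), and (4) follows because $\pi_1(M')$ embeds in $\pi_1(M'\times W)$. The rest of this section proves Theorem \ref{t:embed}.

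\vskip 10pt
\noindent{\bf Step 1: Thickening $K$ to an open $4$-manifold.}
\vskip 5pt

Put $G=\pi_1(K)$. The cells of $\tilde K$ are embedded, and $G$ permutes them freely. For a vertex $x$ of a cell $\sigma$, write $lk_x(\sigma)$ for the corresponding simplex of the graph $\Theta_x=lk_x(\tilde K)$. It is empty when $\sigma=x$. We begin by constructing the directions transverse to the cells.

\vskip 10pt
\noindent{\bf Fact 1:} There is a $3$-dimensional simplicial complex $B$, with a cocompact $G$-action and with finite subcomplexes $B_\sigma$ indexed by the cells of $\tilde K$, such that:
\begin{enumerate}
\item[(a)] $gB_\sigma=B_{g\sigma}$ for all $g\in G$,
\item[(b)] each simplex $\beta$ of $B$ has a {\it carrier}, that is, a cell $\kappa(\beta)$ of $\tilde K$ such that $\beta\subset B_\sigma$ if and only if $\sigma\subset\kappa(\beta)$,
\item[(c)] for each vertex $x$, the complex $L_x=\bigcup_{\sigma\ni x}lk_x(\sigma)*B_\sigma$ is a PL $3$-sphere.
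\end{enumerate}
\vskip 10pt

All choices below are made for one cell in each orbit, and then translated by $G$. For each $2$-cell $\omega$ take a circle $B_\omega$. For each edge $e$ take a $2$-sphere with holes $B_e$, whose boundary circles are the $B_\omega$ with $\omega\supset e$. Match the two orientations of $\omega$ with those of $B_\omega$, and likewise for $e$ and $B_e$. Choose the boundary identifications so that if an orientation of $\omega$ induces one of $e$, then the matching orientation of $B_e$ induces the matching orientation of $B_\omega$.

For a vertex $x$, let $T_x$ be the union of the joins $lk_x(\sigma)*B_\sigma$ over the edges and $2$-cells $\sigma$ containing $x$. The join of $B_\omega$ with the midpoint of $lk_x(\omega)$ is a disk. These disks cut $T_x$ into $3$-balls, one for each edge $e$ at $x$: the ball is the cone from $lk_x(e)$ on the sphere obtained by capping off $B_e$. So $T_x$ is a disjoint union of handlebodies, with boundary $\bigcup_{e\ni x}B_e$.

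Orient the edges away from $x$. The two edges of $\omega$ at $x$ are then induced from opposite orientations of $\omega$. So the orientations of the $B_e$ fit together, and $T_x$ is orientable. Choose a PL embedding of $T_x$ in $S^3$, and let $B_x$ be the closure of the complement. Form $B$ by gluing the $B_x$ along the $B_e$, and triangulate it equivariantly with each $B_\sigma$ a subcomplex. The interiors of the manifolds $B_\sigma$ partition $B$, and $\kappa(\beta)$ is the index of the part containing the interior of $\beta$. This proves {\bf Fact 1}.

\vskip 5pt

{\bf Fact 1} persists under equivariant subdivision, and we now replace $B$ by its barycentric subdivision. This gives three further properties:
\begin{enumerate}
\item[(d)] $B$ is flag and each $B_\sigma$ is a full subcomplex,
\item[(e)] if $v,w$ are adjacent vertices, then one of $\kappa(v),\kappa(w)$ contains the other,
\item[(f)] the vertices have a $G$-invariant coloring by a set $V$ of four colors, with adjacent vertices colored differently.
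\end{enumerate}
For (f), color a barycenter by the dimension of its simplex. Now define
$$\tilde Y=\bigcup_{\beta\subset B_\sigma}\sigma\times[0,\infty)^\beta\ \subset\ \tilde K\times[0,\infty)^{B^{(0)}},\qquad Y=\tilde Y/G.$$
Here $\beta$ may be empty, and $[0,\infty)^\beta$ is the coordinate orthant indexed by its vertices. Every cell has a vertex $(x,0)$, and the link of that vertex is $L_x$. So $Y$ is a PL $4$-manifold without boundary. It has finitely many cells, and it retracts onto $K$.

Let $S=\{1,2,3\}\sqcup V$, and let
$$C=\{t\in[0,\infty)^S: t_1+t_2+t_3=1\}.$$
Listing the barycentric coordinates on $\sigma$ and the coordinates on $[0,\infty)^\beta$ by color defines a map $c:Y\to C$. It takes each cell homeomorphically onto a face of $C$.

\vskip 10pt
\noindent{\bf Step 2: A compact hyperbolic substitute for $C$.}
\vskip 5pt

We cut an arithmetic manifold along hypersurfaces, as Charney and Davis do in \cite{CD}; the use of congruence subgroups goes back to Millson \cite{Mi}. The difference here is that three of the hypersurfaces enclose a triangle.

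Let $(m_1,m_2,m_3)$ be the type of $K$, and let $a\mapsto\bar a$ be the Galois conjugation of $\mathbb Q(\sqrt2)$. The pairs $(a,\bar a)$ are dense in $\mR^2$. So we can pick $a_i=\cos\theta_i\in\mathbb Q(\sqrt2)$ with
$$\pi/m_i\leq\theta_i\leq\pi/2,\qquad\theta_1+\theta_2+\theta_3<\pi,\qquad|\bar a_i|<1/2,$$
taking $a_i=0$ if $m_i=2$. Let $\Delta$ be the hyperbolic triangle with angles $\theta_i$.

\vskip 10pt
\noindent{\bf Fact 2:} There is a compact hyperbolic $(n+2)$-manifold with corners $Q$, whose boundary is a union of totally geodesic, possibly disconnected faces $Q^s$, $s\in S$, such that:
\begin{enumerate}
\item[(i)] near a point $q$, the manifold $Q$ is an intersection of half-spaces in general position, one for each $s$ with $q\in Q^s$,
\item[(ii)] for $\{i,j,k\}=\{1,2,3\}$, each dihedral angle between $Q^j$ and $Q^k$ is $\theta_i$ or $\pi-\theta_i$, and all other dihedral angles are $\pi/2$,
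\item[(iii)] $Q^1\cap Q^2\cap Q^3=\emptyset$,
\item[(iv)] there is a map $\Delta\to\bigcap_{v\in V}Q^v$ taking the side opposite the $i$-th vertex into $Q^i$.
\end{enumerate}
\vskip 10pt

Index seven of the standard basis vectors $e_s$ of $\mR^{n+3}$ by $S$. Define a symmetric bilinear form by declaring the standard basis to be orthonormal, except that $\langle e_j,e_k\rangle=-a_i$ for $\{i,j,k\}=\{1,2,3\}$. The Gram matrix of $e_1,e_2,e_3$ is that of the sides of $\Delta$, so the form has signature $(n+2,1)$. The conjugate form is diagonally dominant, hence positive definite. In the associated hyperbolic space $\mH^{n+2}$, put $H_s=e_s^\perp$. The span of $e_1,e_2,e_3$ defines a hyperbolic plane, which lies in $H_v$ for each $v\in V$. In this plane, $H_1,H_2,H_3$ cut out a copy of $\Delta$.

Let $\Gamma$ be the group of matrices in $GL_{n+3}(\mZ[\sqrt2])$ which preserve the form and $\mH^{n+2}$, and are congruent to the identity modulo an integer $\ell\geq3$. This is a standard arithmetic lattice. It is cocompact since the conjugate form is definite, and torsion free by Minkowski's lemma.

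Only finitely many unit vectors $e\in\mZ[\sqrt2]^{n+3}$ have $e^\perp$ meeting a given compact subset of $\mH^{n+2}$, since both $e$ and $\bar e$ are then bounded. Thus the family of hyperplanes $\gamma H_s$, for $\gamma\in\Gamma$ and $s\in S$, is locally finite. We choose $\ell$ so large that:
\begin{itemize}
\item the finitely many such $e$ with $e^\perp\cap\Delta\neq\emptyset$ are distinct modulo $\ell$, and
\item $\ell>2b$, where $b$ is a positive integer with $ba_i\in\mZ[\sqrt2]$ for all $i$.
\end{itemize}
By the first condition, the only members of the family which meet $\Delta$ are the $H_s$ themselves.

Suppose that $\gamma H_s$ meets $H_t$, and put $z=\langle\gamma e_s,e_t\rangle-\langle e_s,e_t\rangle$. Both terms have absolute value $\leq1$, so $|z|\leq2$. The Cauchy--Schwarz inequality for the conjugate form gives $|\bar z|\leq2$. So $bz/\ell$ is an element of $\mZ[\sqrt2]$ whose norm has absolute value less than one, and $z=0$.

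It follows that the normal vectors $\gamma e_s$ of the hyperplanes through any point have the same inner products as the corresponding $e_s$. In particular each hyperplane has a well defined label $s$, and distinct hyperplanes with the same label are disjoint. The labels $1,2,3$ cannot all occur at one point, as their Gram matrix is indefinite. Every set of labels not containing all three has a positive definite Gram matrix, so the hyperplanes are in general position.

The family cuts $\mH^{n+2}$ into closed convex chambers, and one of them contains $\Delta$. Let $Q$ be the quotient of this chamber by its stabilizer in $\Gamma$, and let $Q^s$ be the union of the faces labeled $s$. Then $Q$ is compact, being a component of $\mH^{n+2}/\Gamma$ cut open along finitely many closed hypersurfaces. This proves {\bf Fact 2}.

\vskip 10pt
\noindent{\bf Step 3: Assembling the manifold.}
\vskip 5pt

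Choose smooth functions $f_s:Q\to[0,\infty)$ such that $f_s$ vanishes exactly on $Q^s$, and has nonzero differential there. By (iii) we can divide $f_1,f_2,f_3$ by their sum. This gives a map $f=(f_s):Q\to C$. As in the Williams construction used in \cite{DJ}, we form the fiber product
$$M=\{(y,q)\in Y\times Q: c(y)=f(q)\}.$$
Thus $M$ is obtained from $Y$ by replacing each cell $\alpha$ with a copy of $Q_\alpha=f^{-1}(c(\alpha))$. This is the intersection of the $Q^s$ over the colors $s$ that do not occur in $\alpha$. There are $6-\dim\alpha$ such colors, so $Q_\alpha$ has dimension $\dim\alpha+n-4$. A geodesic triangulation of $Q$ compatible with its faces makes $M$ a finite piecewise hyperbolic complex.

To describe the links, let $x\in\tilde K$ be a vertex and let $0<\theta<\pi$. Write $L_x(\theta)$ for $L_x$ with the piecewise spherical metric in which the edges of $\Theta_x$ have length $\theta$ and all other edges have length $\pi/2$.

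\vskip 10pt
\noindent{\bf Assertion:} If $x$ has color $i$ and $\pi/m_i\leq\theta<\pi$, then $L_x(\theta)$ is CAT(1).
\vskip 10pt

We postpone the proof to the end of this section, and first deduce:

\vskip 10pt
\noindent{\bf Fact 3:} $M$ is a closed PL $n$-manifold, and it is locally CAT(-1).
\vskip 10pt

Let $(y,q)\in M$, with $y$ in the interior of the cell $\alpha$. Let $I$ be the set of colors missing from $\alpha$, so that $q\in Q^s$ exactly when $s\in I$. Lift $\alpha$ to $\tilde Y$, and pick a vertex $(x,0)$ of the lift. Let $i$ be the color of $x$, and write $\{i,j,k\}=\{1,2,3\}$. Then $i\notin I$.

By (i), the tangent cone of $Q$ at $q$ is the product of $T_qQ_\alpha$ with a simplicial cone. The extreme rays of this cone are indexed by $I$, the ray $s$ being the one not tangent to $Q^s$. By (ii) these rays are pairwise orthogonal, with one exception: if $j,k\in I$, their rays make an angle $\theta\in\{\theta_i,\pi-\theta_i\}$. Otherwise put $\theta=\theta_i$.

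For a cell $\alpha'\supset\alpha$, the tangent cone of $Q_{\alpha'}$ is spanned by $T_qQ_\alpha$ and the rays whose colors occur in $\alpha'$. So the link of $(y,q)$ in $M$ is the spherical join of the unit sphere in $T_qQ_\alpha$ with the link of $\alpha$ in $Y$. The latter, with its metric, is the link of a possibly empty simplex of $L_x(\theta)$. It is a PL sphere of dimension $3-\dim\alpha$ by {\bf Fact 1}, and it is CAT(1) by the {\bf Assertion}. Hence every link in $M$ is a CAT(1) PL $(n-1)$-sphere. The link condition \cite[II.5.2]{BH} now gives {\bf Fact 3}.

\vskip 5pt

Next we map $K$ into $M$. The coloring gives a map $K\to\Delta$; let $g:K\to Q$ be its composite with the map in (iv). For each cell $\sigma$ of $K$ we have $g(\sigma)\subset Q_\sigma$. Using the copy of $Q_\sigma$ in $M$ indexed by $\sigma$, we obtain a map $K\to M$. Its composite with $M\to Y\to K$ takes each simplex into itself, and so is homotopic to the identity. From now on, $M$ denotes the component containing the image of $K$.

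\vskip 10pt
\noindent{\bf Step 4: The smooth structure and the universal cover.}

\vskip 10pt
\noindent{\bf Fact 4:} $M$ is smoothable.
\vskip 10pt

A PL $4$-manifold has a compatible smooth structure, unique up to diffeomorphism. This settles the case $n=4$, and it also shows that $Y$ is smoothable. Now let $n\geq5$.

Choose a smooth embedding $\iota:Q\to\mR^N$, and use $(f,\iota)$ to embed $Q$ in $C\times\mR^N$. This embedding is transverse to the faces of $C\times\mR^N$. So $TQ$ has a complement $E$ in $T(C\times\mR^N)|_Q$ such that, for each $s$, the form $dt_s$ vanishes on $E$ near $Q^s$. Indeed, such splittings of the projection to the normal bundle exist locally by transversality, and a partition of unity patches them together.

The map $\phi(q,e)=(f(q),\iota(q))+e$ satisfies $t_s(\phi(q,e))=f_s(q)$ for $q$ near $Q^s$. Hence it takes a small open disk bundle, which we identify with $E$, homeomorphically onto an open set $U\subset C\times\mR^N$. Moreover it takes $E|_{Q_\alpha}$ onto $U\cap(c(\alpha)\times\mR^N)$. Identifying $c(\alpha)$ with $\alpha$ and gluing over all cells, we find that the pullback $E_M$ of $E$ to $M$ is homeomorphic to an open subset of $Y\times\mR^N$.

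So $E_M$ is smoothable, and so is the total space of any vector bundle over it. Pulling back a complement of $E_M$ in a trivial bundle over $M$, we see that $M\times\mR^{N'}$ is smoothable for some $N'$. By the Product Structure Theorem \cite[Essay I, Theorem 5.1]{KS}, a closed topological manifold of dimension $\geq5$ is smoothable if its product with a Euclidean space is. This proves {\bf Fact 4}.

\vskip 10pt
\noindent{\bf Fact 5:} $\tilde M$ is diffeomorphic to $\mR^n$, and $\partial^\infty\tilde M$ is homeomorphic to $S^{n-1}$.
\vskip 10pt

If a closed PL $n$-manifold has a piecewise Euclidean or piecewise hyperbolic locally CAT(0)-metric, then its universal cover is homeomorphic to $\mR^n$ and the boundary at infinity is homeomorphic to $S^{n-1}$. This is due to Stone \cite{Sto} and Davis--Januszkiewicz \cite[Section 3b]{DJ}; see also \cite[Section I.8]{Da}. For $n\geq5$ nothing more is needed, as $\mR^n$ has a unique smooth structure.

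For $n=4$ we need a PL homeomorphism with $\mR^4$. Stone proves this for piecewise Euclidean metrics. We include an argument for piecewise hyperbolic ones, in the spirit of \cite{AB}. Fix a point $o$ inside a $4$-simplex of $\tilde M$. Each simplex $\tau$ is convex, so it has a unique point $m(\tau)$ closest to $o$. List these points, without repetition, as $z_0=o,z_1,z_2,\dots$ in order of nondecreasing distance from $o$. Let $\mathcal P_j$ be the finite set of simplices with $m(\tau)\in\{z_0,\dots,z_j\}$. A simplex containing a member of $\mathcal P_j$ is again a member. Let $U_j$ be the union of the interiors of these simplices, and let $D_j$ be the union of their dual cells. Then $U_j$ deformation retracts onto $D_j$.

The set $U_j$ contains the convex set $O_j$, consisting of $z_0,\dots,z_j$ and the open ball of radius $\dist(o,z_j)$ about $o$. Also, $U_j$ meets each simplex in a convex set. So moving the barycenter of each $\tau\in\mathcal P_j$ to $m(\tau)$ deforms $D_j$ into $O_j$ within $U_j$. It follows that $D_j$ is contractible.

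For $j\geq 1$, let $\sigma$ be the simplex containing $z_j$ in its interior, and $\sigma^*$ its dual cell. Then $D_j=D_{j-1}\cup\sigma^*$, and $A=D_{j-1}\cap\sigma^*$ lies in $\partial\sigma^*$. By Mayer--Vietoris, $A$ is acyclic. As $\partial\sigma^*$ is a sphere of dimension $\leq3$, a regular neighborhood of $A$ in it is a ball; in dimension three this is Alexander's theorem. The cell $\sigma^*$ collapses to this ball, and then to $A$. Therefore $D_j$ collapses to $D_{j-1}$, and by induction to the point $D_0$. So the regular neighborhoods of $D_j$ in $\tilde M$ are PL balls. Every compact set lies in some $D_j$, and the PL annulus theorem shows that $\tilde M$ is PL homeomorphic to $\mR^4$ (see \cite[Chapter 3]{RS}). This proves {\bf Fact 5}.

\vskip 10pt

It remains to prove the {\bf Assertion}. By Berestovskii's theorem \cite[II.3.14]{BH}, it suffices to show that the Euclidean cone on $L_x(\theta)$ is CAT(0). The cells of this cone are the metric products $\Cone(\tau)\times[0,\infty)^\beta$, where $\tau*\beta$ is a simplex of $L_x$ with $\tau\subset\Theta_x$ and $\beta\subset B_x$. For a vertex $v$ of $B_x$, put $\tau_v=lk_x(\kappa(v))$. By (b) and (d), the join $\tau*\beta$ lies in $L_x$ exactly when $\tau\subset\tau_v$ for all vertices $v$ of $\beta$.

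Order the vertices $v_1,v_2,\dots$ of $B_x$ so that $\dim\tau_{v_j}$ is nonincreasing. Let $P_j$ be the cone on the subcomplex spanned by $\Theta_x$ and $v_1,\dots,v_j$, with its length metric. We show by induction that $P_j$ is CAT(0). This holds for $P_0$, since all cycles in $\Theta_x$ have length $\geq2m_i\theta\geq2\pi$. As $\theta<\pi$, each $\Cone(\tau)$ is convex in $P_0$.

Let $v=v_j$, and let $F$ be the subcomplex of $B_x$ spanned by the neighbors of $v$ among $v_1,\dots,v_{j-1}$. By (e) and the choice of order, $\tau_w\supset\tau_v$ for each vertex $w$ of $F$. Since $B_x$ is flag, it follows that $P_j$ is obtained by gluing $A\times[0,\infty)$ to $P_{j-1}$ along
$$A=\Cone(\tau_v)\times\Cone(F).$$
Define a retraction $P_{j-1}\to A$ by applying the nearest point projection $P_0\to\Cone(\tau_v)$ in the first factor, and setting to zero the coordinates of all vertices outside $F$. As $F$ is full, this map takes each cell into a cell of $A$. It is $1$-Lipschitz on each cell, so it does not increase the lengths of paths. Hence $A$, with its own length metric, is a closed convex subspace of $P_{j-1}$. Then $A\times[0,\infty)$ is CAT(0), and so is $P_j$ by the gluing theorem \cite[II.11.1]{BH}. This proves the {\bf Assertion}, and with it Theorem \ref{t:embed} and the Main Theorem.

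\section{The cubical examples.}

Let $K$ be the square complex of Theorem \ref{t:sq}, and let $G=\pi_1(K)$. The proof of {\bf Fact 1} made no use of the shape or coloring of the cells. So it gives a complex $B$ for this $K$ as well, and after barycentric subdivision we again have (a)--(f).

As in \cite{DJL}, we remove squares with the subdivision $W\mapsto W^*$ of Przytycki and \'Swi\c{a}tkowski. It applies to simplicial complexes of dimension $\leq3$, and is performed simplex by simplex according to a fixed model. The complex $W^*$ is flag and has no squares, and if $U\subset W$ is any subcomplex, then $U^*$ is full in $W^*$ \cite[Lemma 2.10 and Proposition 2.13]{PS}. Using the colors in (f) to identify each simplex with its model, we obtain an equivariant subdivision $B^*$. Define the $3$-spheres $L_x$ and the $4$-manifold $Y$ as before, using $B^*$.

\begin{lemma}\label{l:nosq}
Each $L_x$ is flag and has no squares.
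\end{lemma}

\begin{proof}
We identify the vertices of $\Theta_x$ with the edges $e$ of $\tilde K$ at $x$. The neighbors of $e$ in $B_x^*$ are the vertices of $B_e^*$. By (b), for distinct $e,e'$ the intersection $B_e^*\cap B_{e'}^*$ is $B_\omega^*$ if they lie in a $2$-cell $\omega$, and is empty otherwise.

Consider a set of pairwise adjacent vertices of $L_x$. Those in $\Theta_x$ span a simplex $lk_x(\sigma)$, since $\Theta_x$ has no $3$-cycles. The others lie in $B_\sigma^*$, and span a simplex there because $B_\sigma^*$ is full and flag. So $L_x$ is flag.

Now suppose that $L_x$ contains a square. It does not lie in $B_x^*$, which has no squares, or in $\Theta_x$, which has girth $\geq5$. Non-adjacent vertices of $\Theta_x$ have no common neighbor in $B_x^*$, so the square cannot have two opposite vertices in $\Theta_x$. Two cases remain.

In the first, the square is $(e,e',v',v)$ with $v,v'\in B_x^*$. The edge $vv'$ has both ends in the full subcomplex $(B_e\cup B_{e'})^*$. So it lies in $B_e^*$ or in $B_{e'}^*$, and the square has a diagonal.

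In the second, the square is $(e,v,w,v')$, with $v,v'\in B_e^*$ and $w\in B_x^*\setminus B_e^*$. Let $W$ be the double of $B_x$ along $B_e$. It is a simplicial complex, since $B_e$ is full. If $\bar w$ is the second copy of $w$, then $(v,w,v',\bar w)$ is a square in $W^*$, which is impossible.
\end{proof}

We now apply the reflection trick of Davis \cite{Da}. Let $\mathcal V$ be the finite set of $G$-orbits of vertices of $B^*$. By (f), distinct points of a simplex of $B$ lie in distinct orbits. So the vertices of a simplex of $B^*$ represent distinct elements of $\mathcal V$, and the orthant coordinates define functions $c_v:Y\to[0,\infty)$ for $v\in\mathcal V$. Let $Z$ be the component of
$$\big\{(y,t)\in Y\times[-1,1]^{\mathcal V}: c_v(y)=1-|t_v|\text{ for all }v\in\mathcal V\big\}$$
containing $K\times\{(1,\dots,1)\}$. This is a finite cubical complex. Its cubes have the form $\sigma\times[-1,1]^\beta$, with the remaining coordinates $t_v$ equal to $\pm1$. Its vertex links are the spheres $L_x$, so it is a closed PL $4$-manifold.

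By Gromov's criterion \cite[4.2.C]{Gr1}, a finite cubical complex whose links are flag and have no squares is locally CAT(-1) when its cubes are made into sufficiently small regular hyperbolic cubes. So Lemma \ref{l:nosq} gives property (1) of the Cubical Theorem. Property (2) follows as in the case $n=4$ of {\bf Facts 4} and {\bf 5}. The group $\pi_1(Z)$ is hyperbolic and acts geometrically on a CAT(0) cube complex, so it is virtually special by Agol's theorem \cite{Ag}. Finally, $Z$ retracts onto $K$. So $\pi_1(Z)$ contains $G$, and Theorem \ref{t:sq} gives the rest of property (3).

\section{Concluding remarks.}

In both theorems the obstruction is carried by a $2$-dimensional subgroup. We do not obtain the fixed point property for all of $\pi_1(M)$. Our construction is poorly suited to this, since $M$ comes with a map to a closed hyperbolic manifold.

\vskip 10pt
\noindent{\bf Question:} Is there a closed locally CAT(-1)-manifold, of positive dimension, whose whole fundamental group fixes a point in every isometric action on a Hadamard manifold?
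\vskip 10pt

The Main Theorem passes to finite covers, but our proof of the Cubical Theorem does not. The argument for Theorem \ref{t:sq} compares all the edges of $K$ in just two tangent spaces, and a cover of $K$ has more vertices. This leaves the following open.

\vskip 10pt
\noindent{\bf Question:} Let $Z$ be a closed cubical $4$-manifold whose vertex links are flag and have no squares. Must some finite cover of $Z$ have a Riemannian smoothing?

\end{document}
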